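\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bH}{\mathbf H}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\bw}{\mathbf w}
\newcommand{\br}{\mathbf r}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\Lc}{\mathcal L}
\newcommand{\sa}{\mathsf a}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fh}{\mathfrak h}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

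\begin{document}

\title{Vanishing viscosity and resistivity limit to current-vortex sheets for the two-dimensional incompressible magnetohydrodynamics equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional viscous and resistive incompressible magnetohydrodynamics equations with fixed, piecewise smooth initial data that jump across a curve. Assuming that the horizontal magnetic field is positive and that the jump satisfies a stability condition, we prove that the solutions converge to the ideal current-vortex sheet as the dissipation vanishes, on a time interval independent of the dissipation. The data are not regularized, no smallness or analyticity is required, and the ratio of viscosity to resistivity is any fixed positive number. When the two coefficients are equal, the condition is that the velocity jump be less than the sum of the two Alfv\'en speeds. This threshold is then optimal for the stability of the viscous layer: above it planar layers are nonlinearly unstable, even where the ideal sheet satisfies the Syrovatskii condition.
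\end{abstract}

\section{Introduction and main results}

We consider the incompressible magnetohydrodynamics (MHD) equations on the cylinder $\Omega=\T\times\R$, $\T=\R/2\pi\mathbb Z$:
\begin{equation}\label{mhd}
\begin{cases}
\p_t\bu+\bu\cdot\nabla\bu-\bH\cdot\nabla\bH+\nabla p=\mu\e\Delta\bu,\\
\p_t\bH+\bu\cdot\nabla\bH-\bH\cdot\nabla\bu=\kappa\e\Delta\bH,\\
\nabla\cdot\bu=\nabla\cdot\bH=0.
\end{cases}
\end{equation}
The unknowns are the velocity $\bu=(u,v)$, the magnetic field $\bH=(h,g)$ and the total pressure $p$. We write $U=(\bu,\bH)$. The constants $\mu,\kappa>0$ are fixed, and $0<\e\le1$. The initial value $U_0$ is independent of $\e$ and jumps across a curve $\Gamma_0=\{y=f_0(x)\}$ with $f_0\in C^\infty(\T)$. We make the following assumption.
\begin{itemize}
\item[(H1)] There are constant states $U_\infty^\pm=(u_\infty^\pm,0,h_\infty^\pm,0)$ such that $U_0-U_\infty^\pm$ belongs to $H^\infty=\bigcap_jH^j$ on $\{\pm(y-f_0)>0\}$. The fields $\bu_0,\bH_0$ are divergence free in the sense of distributions, $\bH_0$ is tangent to $\Gamma_0$, and $\inf h_0>0$.
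\end{itemize}
Fix a smooth shear flow $U_\infty(y)$ equal to $U_\infty^\pm$ for $\pm y\ge1$. The classical two-dimensional theory \cite{ST}, applied to $U-U_\infty$, gives a unique global solution $U^\e$ with $U^\e-U_\infty\in C_tL^2\cap L^2_{t,\rm loc}H^1$. It depends continuously on the data in $L^2$, and it lies in $U_\infty+H^\infty$ for $t>0$.

Our aim is to determine the limit of $U^\e$ as $\e\to0$. The expected limit is a \emph{current-vortex sheet}. By this we mean a triple $(f,U,p)$ on $[0,T]$ with the following properties. The function $f$ is Lipschitz, $U$ is bounded and Lipschitz on each side of $\{y=f(t,x)\}$, $\inf h>0$, $U-U_\infty\in L^\infty_tL^2$, and $\nabla p\in L^\infty_t(L^2\cap L^\infty)(\Omega)$. Moreover, \eqref{mhd} holds with $\e=0$ on each side, and
\begin{equation}\label{jump}
\p_tf=v^\pm-u^\pm\p_xf,\qquad g^\pm=h^\pm\p_xf\qquad\text{on }y=f(t,x).
\end{equation}
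Superscripts $\pm$ denote one-sided traces, and $[u]=u^+-u^-$.

Dissipation replaces the jump by a layer of thickness $\sqrt{\e t}$. For small $t$ its profile is
\begin{equation}\label{profile}
\fu=u_0^-+[u_0]\,\vartheta\Big(\frac\eta{\sqrt\mu}\Big),\qquad
\fh=h_0^-+[h_0]\,\vartheta\Big(\frac\eta{\sqrt\kappa}\Big),\qquad
\vartheta(\eta)=\int_{-\infty}^\eta\frac{e^{-r^2/4}}{\sqrt{4\pi}}\,dr .
\end{equation}
Our stability condition is the following.
\begin{itemize}
\item[(H2)] For every $x\in\T$, \ $\sup_\eta(\fu-\fh)(x,\eta)<\inf_\eta(\fu+\fh)(x,\eta)$.
\end{itemize}
If $\mu=\kappa$, or if $[h_0]=0$, then (H2) is equivalent to $|[u_0]|<h_0^++h_0^-$, that is, to
\begin{equation}\label{sum}
|[\bu_0]|<|\bH_0^+|+|\bH_0^-|\qquad\text{on }\Gamma_0 .
\end{equation}
For all $\mu,\kappa$, it holds whenever $|[\bu_0]|<2\min|\bH_0^\pm|$.

We first recall earlier work. The linear stability criterion for planar current-vortex sheets is due to Syrovatskii \cite{Sy} and Axford \cite{Ax}. In two dimensions it reads
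\begin{equation}\label{syr}
|[\bu]|^2<2\big(|\bH^+|^2+|\bH^-|^2\big).
\end{equation}
Compressible sheets were constructed by Chen and Wang \cite{CW} and Trakhinin \cite{T09}, and in two dimensions by Morando, Secchi, Trebeschi and Yuan \cite{MSTY}. For incompressible sheets, Coulombel, Morando, Secchi and Trebeschi \cite{CMST} obtained a priori estimates, and Sun, Wang and Zhang \cite{SWZ} proved local well-posedness; see also \cite{LiuXin}. Cai and Lei \cite{CL} constructed global two-dimensional sheets in a strong field. These works concern the ideal equations.

Without a magnetic field, the Kelvin--Helmholtz instability leads one to work with analytic data. In that setting thin vortex layers were studied for the Euler equations in \cite{BP,CLS,EFM1,EFM2}, and for small viscosity in \cite{CS}.

For MHD at a fixed flat wall, Liu, Xie and Yang \cite{LXY1,LXY2} found that a nondegenerate tangential field allows one to justify the Prandtl expansion in Sobolev spaces. Li and Xie \cite{LX} extended this to inhomogeneous fluids. The key idea of \cite{LX}, inherited from \cite{LXY1,LXY2}, is to modify the unknowns by multiples of the magnetic stream function, so that the terms containing the large vorticity of the layer cancel. That idea is our starting point. For weak solutions there are also conditional criteria of Kato type \cite{NTTZ}. We know of no earlier work that obtains a curved current-vortex sheet as a limit of solutions of \eqref{mhd}.

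Our main result is as follows.

\begin{theorem}\label{T1}
Let $\mu,\kappa>0$, and assume {\rm(H1)} and {\rm(H2)}. There are $T,C>0$, independent of $\e$, with the following properties.
\begin{itemize}
\item[(i)] There is a current-vortex sheet $(f^0,U^0,p^0)$ on $[0,T]$ with data $(f_0,U_0)$. It is unique, up to adding a function of $t$ to $p^0$.
\item[(ii)] For $0<t\le T$ and $0<\e\le1$,
\begin{equation}\label{rate}
\|U^\e(t)-U^0(t)\|_{L^2(\Omega)}\le C(\e t)^{1/8},\qquad
\e\int_0^t\|\nabla U^\e\|_{L^2}^2\,d\tau\le C(\e t)^{1/2}.
\end{equation}
Moreover, $U^\e\to U^0$ locally uniformly on $\{0<t\le T,\ y\ne f^0(t,x)\}$.
\item[(iii)] There is a field line $y=f^\e(t,x)$ of $\bH^\e$, with $f^\e\to f^0$ uniformly, such that
\begin{equation}\label{struct}
\frac1{h^\e}+|U^\e|+|\bH^\e\cdot\nabla U^\e|\le C,\qquad
|\nabla U^\e|\le C+\frac C{\sqrt{\e t}+|y-f^\e(t,x)|}.
\end{equation}
\end{itemize}
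\end{theorem}

Conditions \eqref{sum} and \eqref{syr} agree when $|\bH^+|=|\bH^-|$. Otherwise \eqref{sum} is strictly stronger. The next result shows that the difference is not caused by the method.

\begin{theorem}\label{T2}
Let $\overline U{}^\e$ be the solution of \eqref{mhd} with data $(u^\pm,0,h^\pm,0)$ for $\pm y>0$, where $u^\pm$ and $h^\pm>0$ are constants. Suppose that either
\[
\mu=\kappa\ \text{ and }\ |[u]|>h^++h^-,\qquad\text{or}\qquad [u]^2>2\big((h^+)^2+(h^-)^2\big).
\]
For every $t_*>0$ and $M\in\mathbb N$ there are $\eta_0>0$, a sequence $\e\to0$, times $t_\e=t_*+O(\sqrt\e\,|\log\e|)$, and smooth solutions $U^\e$ of \eqref{mhd} on $[t_*,\infty)$ with an $x$-period of order $\sqrt\e$, such that
\[
\|(U^\e-\overline U{}^\e)(t_*)\|_{H^M}\le\e^M,\qquad \|g^\e(t_\e)\|_{L^\infty}\ge\eta_0 .
\]
\end{theorem}

\begin{remark}
For a planar sheet satisfying (H2), Proposition \ref{Pmain} applies to such perturbations when $t_*$ is small and $M$ is large. It bounds the curvature of the field lines, so that a period of order $\sqrt\e$ forces $g^\e=O(\sqrt\e)$. Thus, apart from the case of equality, \eqref{sum} is the exact stability threshold of planar layers when $\mu=\kappa$, and for all $\mu,\kappa$ when $h^+=h^-$. We do not prove that (H2) is necessary in the other cases. Theorem \ref{T2} concerns stability in $L^\infty$ and does not assert that convergence in $L^2$ fails.

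Instability below the Kelvin--Helmholtz threshold is known in plasma physics as resonant flow instability \cite{TCEG}. We prove it by a long-wave expansion in the manner of \cite{DH}, followed by the method of Grenier \cite{G}.
\end{remark}

\begin{remark}
If $U^\e$ and $U^0$ are compared at equal values of $x$ and of their magnetic stream functions, the $L^2$ error is $O((\e t)^{1/4})$; see \eqref{fluxrate}. Planar sheets show that this rate is optimal. We do not claim that the exponent $1/8$ in \eqref{rate} is optimal.
\end{remark}

The proof of Theorem \ref{T1} has four main points.

(a) The vorticity and the current have size $(\e t)^{-1/2}$ near a curve whose position is unknown. We use the magnetic stream function $\psi$ of the solution itself as the vertical coordinate, as was done for boundary layer equations in \cite{LXY1,LWXZ}. Comparing solutions at fixed $\psi$ replaces a perturbation $U'$ by $U'-\psi'\p_yU/h$ to first order. This is a nonlinear form of the transformation in \cite{LX,LXY2}, and the singular transport terms disappear.

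(b) The new velocity perturbation is not divergence free. At top order, however, it becomes so after we subtract $a$ times the magnetic perturbation, where $a=(u-c)/h$ and $c$ is any smooth function. This is the counterpart of the unknown $\bu'-\nabla^\perp(a\psi')$ of \cite{LX,LXY2}. It leads to the cross-helicity symmetrizer used for ideal sheets in \cite{T05,CMST}, which is positive when $|a|<1$. For $\mu\ne\kappa$ this symmetrizer respects the dissipation only when $|a|<2\sqrt{\mu\kappa}/(\mu+\kappa)$. We avoid that restriction by an effective velocity, in the spirit of \cite{BD}, which makes the two diffusion coefficients equal.

(c) Energy estimates alone do not give uniform $L^\infty$ bounds. As in \cite{MR}, we couple them to a second family of estimates, which here are local on the scale of the layer. These close because $\nabla p$ is an algebraic function of $U$ and of quantities that remain regular across the layer.

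(d) Since the data are discontinuous, the estimates contain the coefficient $C/t$. As is usual for Fuchsian equations, we overcome it by subtracting an approximate solution whose residual vanishes to high order at $t=0$. The construction is uniform in $\e$ and involves no expansion in $\e$.

Section 2 constructs the approximate solution, and Section 3 estimates the error. Theorems \ref{T1} and \ref{T2} are proved in Sections 4 and 5. Two linear lemmas are proved in Appendix A.

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\e$ and $t$. We denote the $L^2$ norm by $\|\cdot\|$, sum over repeated indices, and set
\[
\nabla^\perp=(\p_y,-\p_x),\qquad \ell=\sqrt{\e t},\qquad \varrho(t,z)=(\ell^2+\tanh^2z)^{1/2}.
\]
In Sections 2--4 we take $t\le1$. Since $\varrho\ge\ell$ and $\varrho$ is $1$-Lipschitz in $z$,
\begin{equation}\label{peetre}
\varrho(t,z)\le\varrho(t,z')\,(1+|z-z'|/\ell).
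\end{equation}

\section{Construction of an approximate solution}

We look for fields $\bu=\nabla^\perp\zeta$, $\bH=\nabla^\perp\psi$ and a pressure $p$ for which the residuals
\begin{equation}\label{res}
R_{\bu}=(\p_t+\bu\cdot\nabla-\mu\e\Delta)\bu-\bH\cdot\nabla\bH+\nabla p,\qquad
R_\psi=(\p_t+\bu\cdot\nabla-\kappa\e\Delta)\psi
\end{equation}
vanish to high order at $t=0$. The residual of the second equation of \eqref{mhd} is then $\nabla^\perp R_\psi$. Let $\zeta_0,\psi_0$ be the stream functions of the data, with $\psi_0=0$ on $\Gamma_0$. They are periodic in $x$, because the $x$-averages of $v_0$ and $g_0$ are constant and square integrable in $y$.

\subsection{Coordinates and function classes}

Choose $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[-1,1]$ and $|\chi'|(\|f_0\|_{L^\infty}+1)\le\frac12$. In this section we use the coordinates $(t,x,z)$ defined by
\begin{equation}\label{front}
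y=\Phi(t,x,z)=z+\chi(z)f(t,x),\qquad \p_tf=-\p_x\zeta(t,x,0),\quad f|_{t=0}=f_0,
\end{equation}
and we put $\p=(\p_x,\p_z)$. The symbols $\nabla,\nabla^\perp,\Delta$ always denote the physical operators. Here $\nabla_0,\nabla_0^\perp$ are their expressions at $t=0$. The material derivative and the derivative along $\bH$ become
\begin{equation}\label{transport}
\p_t+u\p_x+w\p_z,\quad w=-\frac{\zeta_x+\chi f_t}{\Phi_z},\qquad\text{and}\qquad
h\p_x-\frac{\psi_x}{\Phi_z}\p_z .
\end{equation}

Let $\X$ be the class of families $F=F^\e(t,x,z)$, defined for $0<t\le T_0$ with some $T_0$ independent of $\e$, such that every function
\[
\varrho^n\p_z^n\p_x^i(t\p_t)^jF
\]
is bounded in $L^2\cap L^\infty$, uniformly in $t$ and $\e$. This class is preserved by $\p_x$, $t\p_t$ and $\varrho\p_z$. It is also preserved by multiplication by any function whose corresponding derivatives are bounded, such as $\ell/\varrho$. If $F,\p_zF\in\X$ and $F|_{z=0}=0$, then $F\in\varrho\X$.

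All our approximations will satisfy $\zeta_x,\zeta_{xz}\in\X$ and $\psi_x\in\varrho\X$. By \eqref{front}, the functions $f_t$ and $(f-f_0)/t$ are then bounded with all their $\p_x$ and $t\p_t$ derivatives, and $w\in\varrho\X$. Hence the spatial parts of both operators in \eqref{transport} preserve $\X$.

Put $m(x)=1+f_0'(x)^2$. The coefficient of $\p_z^2$ in $\Delta-m\p_z^2$ is $O(t)$ for $|z|\le1$. Since $\e=\ell^2/t$, it follows that
\begin{equation}\label{lap}
\e(\Delta-m\p_z^2):\ \varrho^b\X\longrightarrow\big(1+\sqrt{\e/t}\,\big)\varrho^b\X\subset t^{-1/2}\varrho^b\X,\qquad b=0,1 .
\end{equation}
For $\nu\in\{\mu,\kappa\}$ define
\[
\mathcal S_\nu(t)=\exp(\nu\e t\,m(x)\p_z^2),\qquad \mathcal K_\nu F(t)=\int_0^t\mathcal S_\nu(t-\tau)F(\tau)\,d\tau .
\]
The next two lemmas are proved in Appendix A.

\begin{lemma}\label{Lheat}
For $j>-1$ and $b=0,1$, the operator $\mathcal K_\nu$ maps $t^j\varrho^b\X$ into $t^{j+1}\varrho^b\X$. If $F_0(x,z)$ is in $H^\infty$ on each side of $z=0$, then $\mathcal S_\nu F_0\in\X$. If in addition both traces of $F_0$ vanish, then $\mathcal S_\nu F_0\in\varrho\X$.
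\end{lemma}

\begin{lemma}\label{Lhelm}
Every vector field in $\X$ can be written as $\nabla_0q+\nabla_0^\perp r$ with $\p q,\p r\in\X$.
\end{lemma}

\subsection{Leading order approximation}

Set $\zeta^{(0)}=\mathcal S_\mu\zeta_0$, $\psi^{(0)}=\mathcal S_\kappa\psi_0$ and $p^{(0)}=0$. The operator $\mathcal S_\nu$ commutes with $\p_z$, and $[\p_x,\mathcal S_\nu]=\nu\ell^2m'\p_z^2\mathcal S_\nu$. Lemma \ref{Lheat} therefore gives
\[
U^{(0)}-U_\infty(z)\in\X,\qquad \zeta^{(0)}_x,\zeta^{(0)}_{xz}\in\X,\qquad \psi^{(0)}_x\in\varrho\X .
\]
Also $|\psi^{(0)}-\psi_0|\lesssim\ell$, because $\psi_0$ is Lipschitz.

We have $\bu=\mathsf B\,\p\zeta$, where the matrix $\mathsf B$ is a smooth function of $\p\Phi$. This matrix is smooth in $z$ and constant for large $|z|$, and $\p_t\mathsf B$ is bounded. In \eqref{res} the time derivatives of $\zeta^{(0)}$ and $\psi^{(0)}$ cancel the terms with $\e m\p_z^2$. The transport terms lie in $\X$ and $\varrho\X$, respectively. The remaining diffusion terms are estimated as in \eqref{lap}. Those in $R_\psi$ belong to $\ell^2\varrho^{-1}\X+\e\X$. Thus
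\begin{equation}\label{res0}
R^{(0)}_{\bu}\in\big(1+\sqrt{\e/t}\,\big)\X\subset t^{-1/2}\X,\qquad R^{(0)}_\psi\in t^{-1/2}\varrho\X .
\end{equation}

\subsection{Higher order corrections}

\begin{proposition}\label{Papp}
For every integer $k\ge1$ there are $\zeta^a,\psi^a,p^a$ whose residuals satisfy
$R_{\bu}\in t^{k+1}\X$ and $R_\psi\in t^{k+1}\varrho\X$, and such that
\begin{equation}\label{close}
\p(\zeta^a-\zeta^{(0)})\in t^{1/2}\X,\qquad \psi^a-\psi^{(0)}\in t^{1/2}\varrho\X,\qquad \p p^a\in\big(1+\sqrt{\e/t}\,\big)\X .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $R_{\bu}\in t^j\X$ and $R_\psi\in t^j\varrho\X$ for some $j\ge-\frac12$. By Lemma \ref{Lhelm}, $R_{\bu}=\nabla_0q+\nabla_0^\perp r$ with $\p q,\p r\in t^j\X$. Normalize $r(t,0,0)=0$, and add to $(\zeta,\psi,p)$ the corrections
\[
\zeta'=-\mathcal K_\mu r,\qquad \psi'=-\mathcal K_\kappa R_\psi,\qquad p'=-q .
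\]
Since $\zeta'_z=-\mathcal K_\mu r_z$ and $\zeta'_x=\mathcal K_\mu(\mu\e\,\p_xm\,\zeta'_{zz}-r_x)$, Lemma \ref{Lheat} gives $\p\zeta'\in t^{j+1}\X$ and $\psi'\in t^{j+1}\varrho\X$. Update $f$ by \eqref{front}. Then $f_t$ changes by $O(t^{j+1})$ and $f$ by $O(t^{j+2})$. The change of $U$ lies in $t^{j+1}\X$, and the changes of $w$ and $\psi_x$ lie in $t^{j+1}\varrho\X$.

It follows that the transport terms of $R_{\bu}$ and $R_\psi$ change by elements of $t^{j+1}\X$ and $t^{j+1}\varrho\X$. The same holds for the terms produced by the change of $f$ in $\mathsf B$, $\nabla$ and $\Delta$, since $\p_t$ and $\e\p_z^2$ cost at most $t^{-1}$. Finally, \eqref{lap} and $f-f_0=O(t)$ give
\begin{align*}
(\p_t-\mu\e\Delta)(\mathsf B\,\p\zeta')+\nabla p'+\nabla_0^\perp r+\nabla_0q&\in t^{j+1/2}\X,\\
(\p_t-\kappa\e\Delta)\psi'+R_\psi&\in t^{j+1/2}\varrho\X .
\end{align*}
So the new residuals have order $j+\frac12$. We start from \eqref{res0} and repeat this step finitely many times. The last assertion in \eqref{close} follows from \eqref{res0} for the first correction, and from $j\ge0$ for the others.
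\end{proof}

The resulting field $U^a(t)$ is divergence free, lies in $U_\infty+H^\infty$, and tends to $U_0$ in $L^2(\Omega)$ as $t\to0$.

\begin{lemma}\label{Lc}
There are $\sigma>0$ and a function $c(x,s)$ on $\T\times\R$, bounded with all its derivatives, such that
\begin{equation}\label{ca}
h^a\ge2\sigma,\qquad |u^a-c(x,\psi^a)|\le(1-2\sigma)h^a\qquad\text{for }0<t\le T_k .
\end{equation}
Here $\sigma$ and $c$ are independent of $k$ and $\e$, and $T_k>0$ is independent of $\e$.
\end{lemma}

\begin{proof}
We first find $c$ such that, with a uniform margin, $|u_0-c(x,\psi_0)|<h_0$ off $\Gamma_0$ and $|\fu-c(x,0)|<\fh$. Near a point of $\Gamma_0$ a constant has these properties, by (H2). Near any other point we take the value of $u_0$ at that point, and near the two ends of the cylinder we take $u_\infty^\pm$. The inequalities are convex in $c$, so a finite partition of unity in $(x,s)$ gives $c$.

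Now let $t\to0$. On $|z|\le\sqrt\ell$, the difference between $(u^a,h^a)$ and $(\fu,\fh)(x,z/(\ell\sqrt m))$ tends to zero. On $|z|\ge\sqrt\ell$, the difference between $(u^a,h^a)$ and $(u_0,h_0)$ tends to zero. Also $\psi^a-\psi_0\to0$. These limits are uniform in $x,z,\e$, and \eqref{ca} follows.
\end{proof}

\section{Estimates of the error}

Let $U$ be a solution of \eqref{mhd} in $U_\infty+H^\infty$, starting at a time $t_0>0$, with $\inf h>0$. We normalize its magnetic stream function so that $(\p_t+\bu\cdot\nabla-\kappa\e\Delta)\psi=0$.

\subsection{The magnetic stream function as a coordinate}

From now on the independent variables are $(t,x,s)$ with $s=\psi(t,x,y)$. We write $y=Y(t,x,s)$ and
\[
\p=(\p_1,\p_2)=(\p_x,\p_s),\qquad \Lambda=\ell\p,\qquad Z=(\p_x,\ell\p_s).
\]
These operators commute, and each component of $\Lambda$ is a bounded multiple of a component of $Z$. Put $\bn=(-g,h)$ and $J=\Delta\psi=hh_s+gg_s-g_x$. The chain rule gives $dx\,dy=h^{-1}dx\,ds$ and
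\begin{gather*}
\nabla=e_1\p_x+\bn\p_s,\qquad \nabla^\perp=\bH\p_s-e_2\p_x,\qquad \bH\cdot\nabla=h\p_x,\\
\Delta=M_{ij}\p_i\p_j+J\p_s=h\p_i\big(h^{-1}M_{ij}\p_j\big),\qquad
M=\begin{pmatrix}1&-g\\-g&g^2+h^2\end{pmatrix}.
\end{gather*}
The material derivative is $\p_t+u\p_x+\kappa\e J\p_s$. The identities $\bu=\nabla^\perp\zeta$ and $e_1=\nabla^\perp Y$ read
\begin{equation}\label{pot}
\bu=\zeta_s\bH-\zeta_xe_2,\qquad e_1=Y_s\bH-Y_xe_2 .
\end{equation}
Thus $\p Y=(g/h,1/h)$ and $\p\zeta=(ug/h-v,u/h)$ are smooth functions of $U$. The equation for $\psi$ becomes
\begin{equation}\label{Yt}
Y_t=-\zeta_x-\kappa\e J/h .
\end{equation}
With $P=tp$ and $\Lc=M_{ij}\Lambda_i\Lambda_j$, the system \eqref{mhd} multiplied by $t$ is
\begin{equation}\label{flux}
t\p_tU+tA(U)\p_xU+(\nabla P,0)=B\Lc U+Q .
\end{equation}
Here
\[
A(U)=\begin{pmatrix}uI&-hI\\-hI&uI\end{pmatrix},\qquad B=\begin{pmatrix}\mu I&0\\0&\kappa I\end{pmatrix},\qquad
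Q=\big((\mu-\kappa)\,\ell J\,\Lambda_2\bu,\,0\big),
\]
and $Q$ is quadratic in $\Lambda U$. The pressure has the following structure.

\begin{lemma}\label{Lstr}
Define
\begin{gather*}
F_1=-2u\zeta_{xs}+(u^2-h^2)Y_{xs},\qquad F_2=2u\zeta_{xx}-(u^2-h^2)Y_{xx},\qquad q_i=h^{-1}M_{ij}\p_jP-tF_i,\\
G=(P_x,\ q_2,\ t\zeta_{xx},\ tY_{xx}),\qquad G'=(P_s,\ -q_1,\ t\zeta_{xs},\ tY_{xs}).
\end{gather*}
Then
\begin{equation}\label{G}
\p_iq_i=0,\qquad \p_sG=\p_xG',\qquad \p P=\mathcal A(U)G,
\end{equation}
where $\mathcal A$ is a smooth matrix function on $\{h>0\}$. Both $G$ and $G'$ are linear in $(\p P,t\p_xU)$, with coefficients smooth in $U$.
\end{lemma}

\begin{proof}
Put $\{\alpha,\beta\}=\alpha_x\beta_s-\alpha_s\beta_x=\p_x(\alpha\beta_s)-\p_s(\alpha\beta_x)$. The divergence of the momentum equation is $\Delta p=2\det\nabla\bu-2\det\nabla\bH$. Since $v=uY_x-\zeta_x$ and $g=hY_x$,
\[
h^{-1}\Delta p=2\{u,v\}-2\{h,g\}=-2\{u,\zeta_x\}+\{u^2-h^2,Y_x\}=\p_iF_i .
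\]
This is the first identity in \eqref{G}, and the second follows from it. For the third, note that $tF_2$ is a combination of the last two components of $G$, and that $(g^2+h^2)P_s=h(q_2+tF_2)+gP_x$.
\end{proof}

\subsection{The error equations}

We write the approximate solution in its own coordinates $(t,x,s=\psi^a)$. It satisfies \eqref{pot} exactly. It satisfies \eqref{flux} with the additional right-hand side $t\mathbf R$, where
\[
\mathbf R=(R_{\bu},\nabla^\perp R_\psi)-R_\psi\p_sU^a .
\]
The first two identities in \eqref{G} hold for it once $(e_1\cdot R_{\bu},\,\bn^a\cdot R_{\bu})/h^a$ is added to $(F_1,F_2)$. The third then acquires a term linear in $R_{\bu}$. Put $\sR=(R_{\bu},\mathbf R)\in t^{k+1}\X$.

In the coordinates of Section 2, the new derivatives $\p_x$ and $\p_s$ are $\p_x-(\psi^a_x/\psi^a_z)\p_z$ and $(\psi^a_z)^{-1}\p_z$. Hence $Z$ preserves $\X$. Moreover $\varrho(t,\psi^a)$ is comparable to $\varrho(t,z)$, since $\psi^a=O(\ell)$ at $z=0$. From now on $\varrho=\varrho(t,s)$. After decreasing $T_k$, we have for $t\le T_k$ and $|\alpha|\le20$
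\begin{equation}\label{appb}
\big|Z^\alpha(U^a,\p P^a)\big|+\varrho\big|Z^\alpha\p_s(U^a,\p P^a)\big|\le C_0,\qquad
\big\|(Z^\alpha\sR,\ \varrho Z^\alpha\p_s\sR)\big\|_{L^2\cap L^\infty}\le t^k .
\end{equation}
By \eqref{close}, the corrections and $\p P^a$ are $O(t^{1/2})$. Therefore \emph{$C_0$ can be chosen independent of $k$}. All constants in the rest of this section are independent of $k$, $\e$ and $t_0$.

Define the error at equal values of $(t,x,s)$ by
\[
W=(\tilde\bu,\tilde\bH)=U-U^a,\qquad \Pi=P-P^a,
\]
and denote other differences by a tilde. We write $\sa$ for any \emph{coefficient}. By this we mean a sum of products of a smooth function of $(t,\ell,U,U^a)$ with $Z$-derivatives of $(U^a,\p P^a)$. The orders that occur below are covered by \eqref{appb}. Subtracting the equations gives
\begin{equation}\label{err}
t\p_tW+tA(U)\p_xW+(\nabla\Pi,0)-B\Lc W=\sa W+\sa\Lambda W+\sa(\Lambda W,\Lambda W)+\sa\sR ,
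\end{equation}
where $\nabla$ and $\Lc$ are the operators of the exact solution. Similarly, Lemma \ref{Lstr} gives
\begin{gather}
\p_i\big(h^{-1}M_{ij}\p_j\Pi+\sa\,t\p_xW+\sa W+\sa\sR\big)=0,\label{ell}\\
\p_s\tilde G=\p_x\tilde G',\qquad (\tilde G,\tilde G')=\sa\,\p\Pi+\sa\,t\p_xW+\sa W+\sa\sR,\label{G1}\\
\p\Pi=\sa\tilde G+\sa W+\sa\sR .\label{G2}
\end{gather}

\subsection{The a priori estimate}

Integrals are taken with respect to $dx\,ds$. Let $\|F\|_j$ and $\|F\|_{j,\infty}$ be the $L^2$ and $L^\infty$ norms of $(Z^\alpha F)_{|\alpha|\le j}$. For $r\in\R$ put
\[
\omega_r=\frac1\ell\Big(1+\frac{(s-r)^2}{\ell^2}\Big)^{-2},\qquad
[F]_j^2=\sup_r\sum_{|\alpha|\le j}\int\omega_r|Z^\alpha F|^2 .
\]
The Sobolev inequality in the variables $(x,(s-r)/\ell)$ and the trace inequality in $s$ give
\begin{equation}\label{sob}
|F(x,r)|^2\lesssim\sum_{|\alpha|\le2}\int\omega_r|Z^\alpha F|^2,\qquad
\|F\|_{j-2,\infty}\lesssim[F]_j\lesssim\|F\|_j+\|\p_sF\|_j .
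\end{equation}
Let $\mathcal P=\{\Lambda^\beta Z^\alpha:|\beta|\le2,\ |\alpha|\le9\}$, and write $\dot F=t\p_x^{10}F$. Let $\mathcal W$ consist of the weight $\ell$ and the weights $\varrho(t,r)^2\omega_r$, $r\in\R$. Define
\begin{gather*}
E=\sum_{\sP\in\mathcal P}\|\sP W\|^2+\|\dot W\|^2,\qquad
D'=\sum_{\sP\in\mathcal P}\|\Lambda\sP W\|^2,\qquad D=D'+\|\Lambda\dot W\|^2,\\
K=\sup_{\omega\in\mathcal W}\sum_{|\alpha|\le3}\int\omega|Z^\alpha\p_sW|^2,\qquad
\N^2=E+[W]_8^2+K+t^{2k}.
\end{gather*}
Every $Z^\alpha$ of order ten other than $\p_x^{10}$ belongs to $\mathcal P$. Hence
\begin{equation}\label{norms}
\|W\|_{6,\infty}+\|\varrho\p_sW\|_{L^\infty}+t\|W\|_{10}\lesssim\N,\qquad t\|\Lambda W\|_{10}\lesssim D^{1/2}.
\end{equation}
The purpose of this section is to prove the following.

\begin{proposition}\label{Pmain}
There are $k\ge1$ and $T,C>0$, independent of $\e$ and of $t_0\in(0,T)$, such that $\N(t_0)\le2t_0^k$ implies $\N(t)\le Ct^k$ on $[t_0,T]$.
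\end{proposition}

Until the end of the section we assume a priori that $t\le T_k$ and $\N\le\sigma_0$. By \eqref{ca} and \eqref{norms}, we can fix $\sigma_0\le1$ so small that
\begin{equation}\label{a}
h\ge\sigma,\qquad |a|\le1-\sigma,\qquad\text{where }a=\frac{u-c(x,s)}h .
\end{equation}
We estimate products by the following rule, in which each $Z$ or $\Lambda$ counts as one derivative. After Leibniz' formula, every term below is a coefficient times a nonempty product of derivatives of $W,\p\Pi,\tilde G,\sR$ of total order at most $13$. So at most one factor has order greater than $6$. Unless stated otherwise, we estimate a factor of highest order in the norm under consideration and all other factors in $L^\infty$.

\subsection{Pressure estimates}

\begin{lemma}\label{Lp}
We have
\[
\|\p\Pi\|_9+[\p\Pi]_8+[\tilde G]_8\lesssim\N,\qquad \|\Lambda\p\Pi\|_9\lesssim\N+D^{1/2}.
\]
\end{lemma}

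\begin{proof}
Let $\sP=\Lambda^\beta Z^\alpha$ with $|\beta|\le1$ and $|\alpha|\le9$. Apply $\sP$ to \eqref{ell} and test with $\sP\Pi$. Since $M/h$ is uniformly positive,
\begin{equation}\label{pe}
\|\p\sP\Pi\|\lesssim\|[\sP,M/h]\,\p\Pi\|+\|\sP(\sa\,t\p_xW+\sa W+\sa\sR)\| .
\end{equation}
By \eqref{norms}, the last term is $O(\N)$ if $\beta=0$, and $O(\N+D^{1/2})$ if $|\beta|=1$.

Since $\|U\|_{6,\infty}\lesssim1$, induction in \eqref{pe} first gives $\|\p\Pi\|_6\lesssim\N$. Then \eqref{G1} and \eqref{sob} give $[\tilde G]_5\lesssim\N$, and \eqref{G2} gives $\|\p\Pi\|_{3,\infty}\lesssim\N$.

In the remaining commutators, a derivative of $W$ of order at least $7$ is multiplied by a derivative of $\p\Pi$ of order at most $3$, which is now known to be bounded. In all other terms we put $\p\Pi$ in $L^2$. The induction therefore continues, and it proves the stated bounds on $\|\p\Pi\|_9$ and $\|\Lambda\p\Pi\|_9$. By \eqref{G1}, $\|\tilde G\|_8+\|\p_s\tilde G\|_8\lesssim\N$. The two local bounds follow from \eqref{sob} and \eqref{G2}.
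\end{proof}

In particular $\|\p\Pi\|_{6,\infty}+\|\tilde G\|_{6,\infty}\lesssim\N$, and $|t\p_tU|\lesssim1$ by \eqref{flux}.

\subsection{Weighted estimates}

Introduce the matrix
\[
S(a)=\begin{pmatrix}I&-aI\\-aI&I\end{pmatrix}.
\]
It is uniformly positive by \eqref{a}, and $S(a)A(U)$ is symmetric.

\begin{lemma}\label{Len}
Let $(S,B')$ be either $(I,B)$ or $(S(a),\frac{\mu+\kappa}2I)$, and let $\omega>0$ satisfy $|t\p_t\omega|+|Z\omega|\lesssim\omega$. If $t\p_tX+tA(U)\p_xX-B'\Lc X=F$, then, for a constant $c_0>0$,
\[
t\frac d{dt}\int\omega\,SX\cdot X+c_0\int\omega|\Lambda X|^2\le C\int\omega|X|^2+2\int\omega\,F\cdot SX .
\]
\end{lemma}

\begin{proof}
Multiply by $2\omega SX$ and integrate by parts. The matrix $SA$ is symmetric, and $M\otimes SB'$ is uniformly positive. The terms in which a derivative falls on $\omega$, $S$, $A$ or $M$ are bounded by $C\int\omega|X|(|X|+|\Lambda X|)$. Young's inequality finishes the proof.
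\end{proof}

The weights $1/h$, $\omega_r$, and those in $\mathcal W$ satisfy the hypothesis uniformly.

\begin{proposition}\label{Ploc}
We have
\[
([W]_8^2+K)(t)\le([W]_8^2+K)(t_0)+C\int_{t_0}^t\N^2\,\frac{d\tau}\tau .
\]
\end{proposition}

\begin{proof}
Apply $Z^\alpha$, $|\alpha|\le8$, to \eqref{err}, and treat the pressure as a source. The commutator $[Z^\alpha,t\p_t]$ is a constant multiple of $Z^\alpha$. Every factor in the other source terms is a $Z$-derivative of order at most $8$ of $W$, $\Lambda W$, $\p\Pi$ or $\sR$. By Lemma \ref{Lp}, the source $F$ satisfies
\[
\int\omega_r|F|^2\lesssim\N^2+\sum_{|\gamma|\le8}\int\omega_r|\Lambda Z^\gamma W|^2 .
\]
Apply Lemma \ref{Len} with $S=I$, sum over $\alpha$, and use Young's inequality. This gives $t\frac d{dt}\sum_\alpha\int\omega_r|Z^\alpha W|^2\lesssim\N^2$. Integrate in time and take the supremum over $r$.

For $K$, substitute \eqref{G2} in \eqref{err} and apply $Z^\alpha\p_s$ with $|\alpha|\le3$. In each source term exactly one factor carries the additional $\p_s$, and the other factors are bounded. If that factor is a derivative of $W$, it is bounded by $|Z^\gamma\p_sW|$ or $|\Lambda Z^\gamma\p_sW|$ with $|\gamma|\le3$. Such terms are treated as above.

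Otherwise $\p_s$ falls on a derivative of $U^a$, $\p P^a$, $\sR$ or $\tilde G$. By \eqref{appb}, \eqref{G1} and Lemma \ref{Lp}, the term is then bounded by $\varrho^{-1}F$ with $\|F\|_{L^2\cap L^\infty}\lesssim\N$. For every $\omega\in\mathcal W$,
\[
\int\omega\varrho^{-2}F^2\lesssim\|F\|_{L^2\cap L^\infty}^2 .
\]
This follows from $\int_{-1}^1\varrho^{-2}ds\lesssim\ell^{-1}$ if $\omega=\ell$, and from \eqref{peetre} for the other weights. Lemma \ref{Len} now gives the bound on $K$.
\end{proof}

\subsection{Estimates of the mixed derivatives}

We write $F\equiv F'$ if $\|F-F'\|\lesssim\N+D^{1/2}$, and we put $\mathcal T_\nu=t\p_t+tu\p_x-\nu\Lc$.

\begin{lemma}\label{Lcom}
For $\sP\in\mathcal P$ and for $\sP=t\p_x^{10}$,
\begin{equation}\label{lin}
\mathcal T_\mu\sP\tilde\bu-th\p_x\sP\tilde\bH+\nabla\sP\Pi\equiv0,\qquad
\mathcal T_\kappa\sP\tilde\bH-th\p_x\sP\tilde\bu\equiv0 .
\end{equation}
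\end{lemma}

\begin{proof}
Apply $\sP$ to \eqref{err}. Again $[\sP,t\p_t]$ is a multiple of $\sP$. Let $\sP\in\mathcal P$. A derivative of $W$ that comes from differentiating a coefficient is controlled by $E$. In a commutator, at least one letter of $\sP$ falls on the coefficient. The highest remaining factors are therefore as follows:
\[
\begin{array}{ll}
t[\sP,A]\p_xW: & \Lambda^2Z^9W\ \text{ or }\ t\Lambda Z^{10}W,\\[2pt]
{[\sP,M]}\Lambda^2W\text{ and the right side of \eqref{err}}:\quad & \Lambda^3Z^9W,\\[2pt]
{[\sP,\bn]}\p_s\Pi: & \Lambda Z^9\p\Pi .
\end{array}
\]
For $\sP=t\p_x^{10}$ they are $t\p_x^{10}W$, $t\Lambda\p_x^{10}W$, $\Lambda^2\p_x^9W$ and $\p_x^9\p\Pi$. All of these are $\equiv0$, by \eqref{norms} and Lemma \ref{Lp}.
\end{proof}

\begin{proposition}\label{Pmix}
We have
\begin{equation}\label{mix}
t\frac d{dt}\sum_{\sP\in\mathcal P}\int\frac{|\sP W|^2}h+c_0D'\le C\N(\N+D^{1/2}).
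\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{Len} to \eqref{lin} with $S=I$ and $\omega=1/h$. It remains to bound
\[
I_\sP=\int h^{-1}\nabla\sP\Pi\cdot\sP\tilde\bu,\qquad \sP=\Lambda^\beta Z^\alpha .
\]
If $\beta=0$, then $|I_\sP|\lesssim\N^2$ by Lemma \ref{Lp}. If $\beta\ne0$, the same lemma gives $\|\sP\Pi\|\lesssim\ell(\N+D^{1/2})$. Subtracting the two divergence constraints gives $\p_x\tilde u+\bn\cdot\p_s\tilde\bu=-\tilde\bn\cdot\p_s\bu^a$. Hence
\[
\ell\,\nabla\cdot\sP\tilde\bu=-[\sP,\bn]\cdot\Lambda_2\tilde\bu-\sP(\tilde\bn\cdot\Lambda_2\bu^a).
\]
Since $\Lambda_2=Z_2$, every derivative of $W$ on the right is given by an operator in $\mathcal P$. Thus $\ell\|\nabla\cdot\sP\tilde\bu\|\lesssim\N$. Integrating by parts, $|I_\sP|\lesssim\N(\N+D^{1/2})$.
\end{proof}

\subsection{Estimate of the highest tangential derivative}

Put $\nu=\frac12(\mu+\kappa)$ and $\theta=\frac12(\kappa-\mu)$. Define
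\[
\bb=h^{-1}\Lc\,\p_x^9\tilde\bH,\qquad \bw=\dot{\tilde\bu}+\theta\bb,\qquad X=(\bw,\dot{\tilde\bH}).
\]
Then
\begin{equation}\label{b}
\|\bb\|^2\lesssim\sum_{\sP\in\mathcal P}\|\sP W\|^2,\qquad \|\Lambda\bb\|^2\lesssim D'+\N^2 .
\end{equation}

\begin{proposition}\label{Ptop}
For a constant $c_1>0$,
\begin{equation}\label{top}
t\frac d{dt}\int\frac{S(a)X\cdot X}h+c_1\|\Lambda\dot W\|^2\le CD'+C\N(\N+D^{1/2}).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Equal diffusion coefficients.} Take $\sP=\Lambda_i\Lambda_j\p_x^9$ in the second equation of \eqref{lin}, and multiply by $M_{ij}/h$. The functions $\mathcal T_\kappa(M/h)$ and $Z(M/h)$ are bounded. Therefore
\[
\mathcal T_\kappa\bb\equiv\Lc\dot{\tilde\bu},\qquad th\p_x\bb\equiv\Lc\dot{\tilde\bH}.
\]
We have $\mathcal T_\nu=\mathcal T_\mu-\theta\Lc=\mathcal T_\kappa+\theta\Lc$. Together with \eqref{lin} for $\sP=t\p_x^{10}$, this gives
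\begin{equation}\label{eq}
\mathcal T_\nu\bw-th\p_x\dot{\tilde\bH}+\nabla\dot\Pi\equiv\theta^2\Lc\bb,\qquad
\mathcal T_\nu\dot{\tilde\bH}-th\p_x\bw\equiv0 .
\end{equation}
We apply Lemma \ref{Len} with $S=S(a)$ and $\omega=1/h$. The first equation in \eqref{eq} is then tested with $\bw-a\dot{\tilde\bH}$. Integration by parts gives
\begin{equation}\label{Lb}
\Big|\int h^{-1}\Lc\bb\cdot(\bw-a\dot{\tilde\bH})\Big|\lesssim\|\Lambda\bb\|\,(\|\Lambda X\|+\|X\|).
\end{equation}

\emph{Step 2. Cancellation of the pressure.} Subtracting the identities \eqref{pot} for $U$ and $U^a$ gives
\begin{equation}\label{diffpot}
\tilde\bu=\nabla^\perp\tilde\zeta+\zeta^a_s\tilde\bH,\qquad 0=\nabla^\perp\tilde Y+Y^a_s\tilde\bH .
\end{equation}
Here $\p\tilde\zeta$ and $\p\tilde Y$ have the form $\sa W$. Apply $\p_x^j$ with $j=9,10$, and recall that $\nabla^\perp=\bH\p_s-e_2\p_x$. Collecting the terms with $j$ derivatives on $W$, we obtain
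\[
\p_x^j\tilde\bu=\nabla^\perp\p_x^j\tilde\zeta+\frac uh\,\p_x^j\tilde\bH+\br_j,\qquad
0=\nabla^\perp\p_x^j\tilde Y+\frac1h\,\p_x^j\tilde\bH+\br_j' .
\]
The remainders are sums of coefficients times nonempty products of factors $\p_x^iW$, with each $i\le j-1$ and total order at most $j$. Since $\Delta$ commutes with $\nabla^\perp$, it follows that
\[
\bw-a\dot{\tilde\bH}=\nabla^\perp\big(\dot{\tilde\zeta}-c\dot{\tilde Y}-\theta\ell^2\Delta\p_x^9\tilde Y\big)+\br,
\]
where
\[
\br=\dot{\tilde Y}\nabla^\perp c+t(\br_{10}-c\,\br_{10}')+\theta\big(\bb-\ell^2\Delta(h^{-1}\p_x^9\tilde\bH)\big)-\theta\ell^2\Delta\br_9' .
\]
We have $\dot{\tilde Y}=t\p_x^9(\sa W)$ and $\ell^2\Delta=\Lc+\ell J\Lambda_2$. In the third term of $\br$, the terms with two $\Lambda$'s on $\p_x^9\tilde\bH$ cancel. The highest factors in $t\p_x\br$ are therefore $t\p_x^{10}W$, $t\Lambda\p_x^{10}W$ and $\Lambda^2\p_x^9W$. Hence $t\br\equiv0$ and $t\p_x\br\equiv0$.

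Square integrable fields of the forms $\nabla\phi$ and $\nabla^\perp\phi'$ on $\Omega$ are orthogonal. So only $\br$ contributes to the pressure term. One integration by parts in $x$ gives
\begin{equation}\label{ptop}
\Big|\int h^{-1}\nabla\dot\Pi\cdot(\bw-a\dot{\tilde\bH})\Big|\lesssim\|\p\Pi\|_9\,\big(\|t\br\|+\|t\p_x\br\|\big)\lesssim\N(\N+D^{1/2}).
\end{equation}
Finally $\|\Lambda\dot W\|\lesssim\|\Lambda X\|+\|\Lambda\bb\|$. The estimate \eqref{top} follows from \eqref{b}, \eqref{Lb}, \eqref{ptop} and Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmain}]
Add a large fixed multiple of \eqref{mix} to \eqref{top}, and use Young's inequality. By \eqref{b}, we obtain a functional $\mathcal F$ equivalent to $E$ with $t\mathcal F'\lesssim\N^2$. Together with Proposition \ref{Ploc}, this gives
\[
\N(t)^2\le C_1\N(t_0)^2+t^{2k}+C_1\int_{t_0}^t\N^2\,\frac{d\tau}\tau ,
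\]
as long as the a priori assumption holds. The constant $C_1$ does not depend on $k$, so we may now fix $k\ge\max(C_1,1)$. The supremum $\Sigma$ of $\N^2/t^{2k}$ then satisfies $\Sigma\le4C_1+1+\Sigma/2$. Thus $\N^2\le(8C_1+2)t^{2k}$. Choose $T\le T_k$ so that $(8C_1+4)T^{2k}\le\sigma_0^2/4$. The solution is smooth and global for each $\e>0$, so a continuity argument shows that the a priori assumption holds on all of $[t_0,T]$.
\end{proof}

\section{Proof of the main theorem}

\emph{Step 1. Bounds for the solution with discontinuous data.}
Fix $k,T$ as in Proposition \ref{Pmain}. Apply it to the solution with $U(t_0)=U^a(t_0)$ and $\psi(t_0)=\psi^a(t_0)$, for which $\N(t_0)=t_0^k$. Combining it with Proposition \ref{Papp} and Lemma \ref{Lp}, we obtain \eqref{a} and
\begin{equation}\label{unif}
\begin{gathered}
\|U\|_{6,\infty}+\|U-U_\infty(s)\|_2\lesssim1,\qquad |\p_sU|\lesssim\varrho^{-1},\qquad \|\Lambda U\|_1\lesssim\ell^{1/2},\\
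\|\p p\|_{6,\infty}+\|\p p\|\lesssim1+\sqrt{\e/t}.
\end{gathered}
\end{equation}
The bound on $\Lambda U$ uses the weight $\ell$ in $K$. Consequently the viscous terms $\mathcal V=t^{-1}(B\Lc U+Q)$ satisfy
\begin{equation}\label{visc}
\|\mathcal V\|+\|\e J\|\lesssim\e^{1/4}t^{-3/4}.
\end{equation}
By \eqref{flux} and \eqref{Yt}, we also have
\begin{equation}\label{time}
|\p_tU|\lesssim t^{-1/2}+|\mathcal V|\lesssim t^{-1},\qquad \|\p_tU\|\lesssim t^{-3/4},\qquad |Y_t|\lesssim t^{-1/2}.
\end{equation}

Let $t_0\to0$ with $\e$ fixed. Since $U^a(t_0)\to U_0$ in $L^2(\Omega)$, these solutions converge to $U^\e$. The convergence is smooth for $t>0$, by parabolic regularity. By \eqref{time}, the functions $Y$ converge locally uniformly along a subsequence, and the limit at $t=0$ is the inverse of $\psi_0$. Hence \eqref{a} and \eqref{unif}--\eqref{time} hold for $U^\e$ on $(0,T]$. By Fatou's lemma, $\|U^\e(t)-U_0\|\lesssim t^{1/4}$ in the variables $(x,s)$.

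With $f^\e=Y^\e(t,x,0)$, this proves \eqref{struct}. It also gives $\|\nabla U^\e\|^2\lesssim\ell^{-1}$, and hence the second bound in \eqref{rate}.

\medskip
\emph{Step 2. Existence of the sheet.}
By the Arzel\`a--Ascoli theorem, a subsequence of $U^\e(t,x,s)$ converges locally uniformly on $\{t>0,\ s\ne0\}$ to a function $U^0$. We may assume that $Y^\e\to Y^0$ locally uniformly and that $\p p^\e$ converges weakly to $\p p^0$. By \eqref{visc}, the limit satisfies
\begin{equation}\label{ideal}
\p_tU^0+A(U^0)\p_xU^0+(e_1p^0_x+\bn^0p^0_s,\,0)=0,\qquad Y^0_t=-\zeta^0_x,\qquad U^0|_{t=0}=U_0 .
\end{equation}
It also satisfies \eqref{pot}, \eqref{G} and \eqref{a}. The functions $\p_x^jU^0$ and $\p_x^j\p p^0$ are bounded for $j\le6$. Hence $\p_tU^0$ is bounded too.

By \eqref{G}, the pressure term in \eqref{ideal} is a smooth function of $U^0$ times $G^0/t$, and $G^0/t$ is Lipschitz in $s$ with values in $H^1(\T)$. For fixed $s$, \eqref{ideal} is a symmetric hyperbolic system on $\T$. If $s$ and $s'$ have the same sign, the $H^1(\T)$ energy estimate for the difference gives
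\[
|U^0(t,x,s)-U^0(t,x,s')|\lesssim|s-s'| .
\]
Thus $U^0$ is Lipschitz on each side of $s=0$. The functions $\zeta^0_x$ and $Y^0_x$ are continuous across $s=0$, because their $s$-derivatives are bounded. So $f^0=Y^0(t,x,0)$ satisfies \eqref{jump}. The change of variables $y=Y^0$ is bi-Lipschitz, and it turns \eqref{ideal} into the ideal equations on each side. We have obtained a current-vortex sheet.

\medskip
\emph{Step 3. Uniqueness and the rate.}
Let $U$ be either $U^\e$ or any current-vortex sheet with the same data. In the second case we normalize $\psi=0$ on the sheet. Then $(\p_t+\bu\cdot\nabla)\psi$ has zero gradient on each side and vanishes on the sheet. So \eqref{Yt} and \eqref{flux} hold with $\e=0$.

Denote by a hat the difference between a quantity for $U$ and the same quantity for $U^0$, at equal $(t,x,s)$. We use the operators $\nabla,\nabla^\perp$ of $U$. Put
\[
X=(\hat\bu-\hat Y\nabla^\perp c,\ \hat\bH),\qquad a^0=(u^0-c)/h^0 .
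\]
As in \eqref{diffpot},
\begin{equation}\label{hat}
\hat\bu-\hat Y\nabla^\perp c-a^0\hat\bH=\nabla^\perp(\hat\zeta-c\hat Y).
\end{equation}
The function $\hat Y$ is bounded and vanishes at $t=0$. Moreover, $\|\p\hat Y\|\lesssim\|\hat U\|$ and $\|\hat Y_t\|\lesssim\|\hat U\|+\e^{1/4}t^{-3/4}$. Subtract \eqref{ideal} from the equation for $U$. Since $\p_xU^0$ and $\p p^0$ are bounded, \eqref{visc} and \eqref{time} give
\[
\big\|\p_tX+A(U)\p_xX+(\nabla\hat p,0)\big\|\lesssim t^{-1/2}(\|\hat U\|+\|\hat Y\|)+\e^{1/4}t^{-3/4}.
\]
The energy $\mathcal E=\int h^{-1}S(a^0)X\cdot X+\|\hat Y\|^2$ is equivalent to $\|\hat U\|^2+\|\hat Y\|^2$. In its derivative the pressure term vanishes, by \eqref{hat}. The derivatives $\p_ta^0$ and $\p_xa^0$ are bounded. Since $X$ is bounded, $|\p_th||X|^2\lesssim t^{-1/2}|X|^2+|\mathcal V||X|$. Therefore
\[
\mathcal E'\lesssim t^{-1/2}\mathcal E+\e^{1/4}t^{-3/4}\mathcal E^{1/2},\qquad \mathcal E(0)=0,
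\]
and Gronwall's inequality gives
\begin{equation}\label{fluxrate}
\|\hat U(t)\|+\|\hat Y(t)\|_{H^1}\lesssim(\e t)^{1/4}.
\end{equation}
For $\e=0$ this proves uniqueness. For $\e>0$ it shows that the whole family converges in Step 2. This gives the uniform convergence statements in (ii) and (iii).

\medskip
\emph{Step 4. Return to the physical variables.}
At the point $y=Y^\e(t,x,s)$ we have $\psi^\e=s$ and $|\psi^0-s|\lesssim|\hat Y(t,x,s)|$. If $\psi^\e$ and $\psi^0$ have the same sign there, Step 2 shows that the physical values of $U^\e$ and $U^0$ differ by $O(|\hat U|+|\hat Y|)$. The other points lie between the graphs of $f^\e$ and $f^0$. By \eqref{fluxrate} and the trace inequality, they fill an area $\|\hat Y(t,\cdot,0)\|_{L^1(\T)}\lesssim(\e t)^{1/4}$. Both solutions are bounded, so the first bound in \eqref{rate} follows. Theorem \ref{T1} is proved. \qed

\section{Instability above the threshold}

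We now prove Theorem \ref{T2}. Divide $t-t_*$, $x$ and $y$ by $\delta=\sqrt{\e t_*}$. This replaces $\e$ in \eqref{mhd} by $\e'=\sqrt{\e/t_*}$. At the new initial time, the planar solution is the fixed profile $\overline U(y)=(\fu,0,\fh,0)(y)$ of \eqref{profile}. The notation of this section is independent of Sections 2--4, except for the matrices $A$ and $B$.

\subsection{A growing mode}

\begin{lemma}\label{Lmode}
Under the assumptions of Theorem \ref{T2}, for every small $\xi>0$ the ideal equations linearized at $\overline U$ have a smooth nonzero solution proportional to $e^{i\xi(x-zt)}$, with $\im z>0$, that decays exponentially in $y$.
\end{lemma}

\begin{proof}
Take the perturbed stream functions $\zeta=(\fu-z)\phi(y)$ and $\psi=\fh\,\phi(y)$, times $e^{i\xi(x-zt)}$. The induction equation holds identically. The vorticity equation becomes $(\mathcal D\phi')'=\xi^2\mathcal D\phi$, where $\mathcal D=(\fu-z)^2-\fh^2$ does not vanish for $\im z>0$. Equivalently,
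\begin{equation}\label{ode}
\phi'=\xi\varpi/\mathcal D,\qquad \varpi'=\xi\mathcal D\phi .
\end{equation}
The limits $\mathcal D_\pm$ of $\mathcal D$ at $\pm\infty$ satisfy
\[
\mathcal D_++\mathcal D_-=2(z-u_m)^2-2d,\qquad u_m=\frac{u^++u^-}2,\qquad d=\frac{(h^+)^2+(h^-)^2}2-\frac{[u]^2}4 .
\]
If $d<0$, put $z_0=u_m+i\sqrt{-d}$.

If $d\ge0$, then $\mu=\kappa$ and $h^+\ne h^-$. By reflection we may assume that $h^+>h^-$ and $[u]>0$. Put $z_0=u_m-\sqrt d$. We have $[u]/2>h^-$ and
\[
\big([u]/2-h^-\big)^2-d=\tfrac12\big(([u]-h^-)^2-(h^+)^2\big)>0 .
\]
Hence $z_0>u^-+h^-$. So $\mathcal D_-=-\mathcal D_+>0$ at $z_0$, and therefore $|z_0-u^+|<h^+$. Since $\mu=\kappa$, the functions $\fu\pm\fh$ are monotone. It follows that $\fu-\fh-z_0$ is negative and bounded away from zero. It also follows that $\fu+\fh-z_0$ has exactly one zero $y_0$, at which its derivative is positive.

In both cases, let $z$ be near $z_0$, with $\im z$ bounded below by a fixed positive multiple of $\xi$. Put $L=|\log\xi|$. Then $\int_{-L}^L(|\mathcal D|+|\mathcal D|^{-1})\,dy\lesssim L$. The function $\mathcal D$ approaches its nonzero limits at a Gaussian rate. By the usual Volterra iteration, the solutions $(\phi,\varpi)$ of \eqref{ode} that decay at $\mp\infty$ can be normalized to be analytic in $z$ and equal to $(1,\pm\mathcal D_\mp)+O(\xi^2)$ at $y=\mp L$. Integrating \eqref{ode} over $[-L,L]$, we find that their Wronskian is
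\begin{equation}\label{evans}
(1+2\xi L)(\mathcal D_++\mathcal D_-)+\xi\,\mathcal I(z)+O(\xi^2L^2),\qquad
\mathcal I(z)=\int_\R\frac{(\mathcal D-\mathcal D_+)(\mathcal D-\mathcal D_-)}{\mathcal D}\,dy .
\end{equation}
If $d<0$, Rouch\'e's theorem gives a zero near $z_0$.

Let $d\ge0$. By the Plemelj formula, $\mathcal I(z)$ has a limit $\mathcal I_0$ as $z\to z_0$ in the upper half-plane, and
\[
\im\mathcal I_0=-\frac{\pi\,\mathcal D_+(z_0)\mathcal D_-(z_0)}{2\fh(y_0)\,(\fu+\fh)'(y_0)}>0 .
\]
The polynomial $2(z-u_m)^2-2d+\xi\mathcal I_0$ has the root $z_\xi=u_m-(d-\xi\mathcal I_0/2)^{1/2}$, with the principal square root. Its imaginary part is positive, of order $\xi$ if $d>0$ and of order $\sqrt\xi$ if $d=0$. On the circle $|z-z_\xi|=\frac12\im z_\xi$, the modulus of the polynomial is bounded below by a multiple of $\xi$, while its difference from \eqref{evans} is $o(\xi)$. Rouch\'e's theorem again gives a zero with $\im z>0$.
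\end{proof}

\subsection{Nonlinear growth}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix a wave number $\xi_0$ given by Lemma \ref{Lmode}, and work with the $x$-period $2\pi/\xi_0$. Let $\e\to0$ along the sequence for which $\xi_0/\delta$ is an integer. After the pressure is eliminated, $W=U-\overline U$ solves
\begin{equation}\label{pert}
\p_tW=\mathbb LW+\mathbb B(W,W)+\e'B\Delta(\overline U+W),
\end{equation}
where $\mathbb L$ is the ideal linearized operator and $\mathbb B$ is bilinear.

Let $\mathbb L_\xi$ be the restriction of $\mathbb L$ to the wave number $\xi$, acting on divergence free fields in $H^j(\R)$. It is bounded, and $\mathbb L_0=0$. For $\xi\ne0$, the operator $\mathbb L_\xi+i\xi A(\overline U)$ involves $W$ only through $v\overline U{}'$ and $g\overline U{}'$. The divergence constraints give $v,g\in H^{j+1}$, so this operator is compact into $H^j$ and bounded into $H^{j+1}$. For $\re\lambda>0$, multiplication by $\lambda+i\xi A(\overline U)$ is invertible. Hence $\lambda-\mathbb L_\xi$ is semi-Fredholm, and its kernel consists of $H^\infty$ functions. It is invertible for large $\lambda$, so its index is zero and its inverse is meromorphic in $\re\lambda>0$.

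Let $\gamma_*$ be the supremum of the real parts of the eigenvalues of $\mathbb L_\xi$ over $\xi\in\xi_0\mathbb Z$. It is positive by Lemma \ref{Lmode}, and finite by the $L^2$ energy estimate. Choose an eigenvalue $\lambda$, with wave number $\xi$, such that $\gamma=\re\lambda>\gamma_*/2$. For a small amplitude $\iota$ consider
\[
W^{\rm app}=\sum_{a+b\le n}\ \sum_{j\le n'}\iota^{a+b}(\e')^j\,e^{(a\lambda+b\bar\lambda)t+i(a-b)\xi x}\,\Phi_{abj}(t,y).
\]
Here $\Phi_{000}=0$, $\Phi_{100}$ is the eigenfunction, and $\Phi_{010}$ is its conjugate. Substitution in \eqref{pert} determines the other profiles, by induction on $a+b+j$, from equations
\[
(\p_t+\lambda_{ab}-\mathbb L_{(a-b)\xi})\Phi_{abj}=F_{abj},\qquad \lambda_{ab}=a\lambda+b\bar\lambda .
\]
The right side is a polynomial in $t$ with coefficients in $H^\infty$. If $\widehat F_{abj}$ is its Laplace transform, a solution of the same kind is
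\[
\Phi_{abj}=\operatorname*{Res}_{z=0}\ e^{zt}\,(z+\lambda_{ab}-\mathbb L_{(a-b)\xi})^{-1}\widehat F_{abj}(z).
\]
With this choice $W^{\rm app}$ is real and $\Phi_{00j}(0)=0$. The profiles $\Phi_{ab0}$ do not depend on $t$, because $\re\lambda_{ab}>\gamma_*$ when $a+b\ge2$.

Let $W$ be the solution of \eqref{pert} with data $W^{\rm app}(0)$. As long as $\|\nabla W^{\rm app}\|_{L^\infty}\le1$, the $L^2$ estimate for $W-W^{\rm app}$ has a growth rate $C_*$ depending only on $\overline U$. Fix $n\ge1$ with $(n+1)\gamma>C_*$. Put $\iota=\e^{2M+2}$, and fix $n'$ so that $(\e')^{n'}\le\iota^{n+1}$ for small $\e$.

Consider the times at which $\iota e^{\gamma t}\le\eta$, where $\eta>0$ is small and independent of $\e$. Then $t\lesssim|\log\e|$, so the terms with $j\ge1$ tend to zero with $\e$. Hence $\|\nabla W^{\rm app}\|_{L^\infty}\le1$, and the residual of $W^{\rm app}$ is $O((\iota e^{\gamma t})^{n+1})$ in $L^2$. Gronwall's inequality gives $\|W-W^{\rm app}\|\lesssim(\iota e^{\gamma t})^{n+1}$. At the time when $\iota e^{\gamma t}=\eta$, we therefore have
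\[
W=2\eta\re\big(e^{i(\xi x+t\im\lambda)}\Phi_{100}\big)+O(\eta^2)+o(1)\qquad\text{in }L^2 .
\]
The $g$-component of $\Phi_{100}$ is not zero. Otherwise the relation $(\lambda+i\xi\fu)g=i\xi\fh v$ and the divergence constraints would give $\Phi_{100}=0$. For small fixed $\eta$, the $L^2$ norm of $g$ on a suitable bounded set is thus bounded below, and so is its $L^\infty$ norm.

In the original variables the elapsed time is $O(\delta|\log\e|)$ and the period is $2\pi\delta/\xi_0$. The initial perturbation has $H^M$ norm $O(\iota\delta^{-M})$, which is at most $\e^M$ for small $\e$.
\end{proof}

\section*{Appendix A}

\begin{proof}[Proof of Lemma \ref{Lheat}]
A family $F$ lies in $\varrho^b\X$ exactly when all the functions $\varrho^{n-b}\p_z^n\p_x^i(t\p_t)^{i'}F$ are uniformly bounded in $L^2\cap L^\infty$. Put $\Gamma=\vartheta'$ and $\Gamma_\lambda=\lambda^{-1}\Gamma(\cdot/\lambda)$. Then
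\[
\mathcal K_\nu(t^jF)=t^{j+1}\int_0^1\theta^j\,\Gamma_\lambda*_zF(\theta t)\,d\theta,\qquad \lambda=\ell\sqrt{\nu(1-\theta)m(x)}\lesssim\ell .
\]
When $\p_x$ or $t\p_t$ falls on the kernel, it replaces $\Gamma$ by another Schwartz function, times a smooth function of $x$. So it suffices to bound
\[
\varrho(t,z)^{n-b}\,\p_z^n\big(\Gamma_\lambda*_zF(\theta t)\big)
\]
in $L^2\cap L^\infty$, uniformly in $\theta$, for any Schwartz function $\Gamma$.

If $\theta\ge\frac12$, then $\varrho(\theta t,\cdot)$ is comparable to $\varrho(t,\cdot)$. We put the derivatives on $F$, move the weight under the integral by \eqref{peetre}, and apply Young's inequality.

If $\theta<\frac12$, then $\lambda$ is comparable to $\ell$. Split $F(\theta t)$ by a smooth cutoff in $z/\ell(t)$ into parts supported in $|z|\ge\ell$ and $|z|\le2\ell$. On the support of the first part the two weights are again comparable, and the previous argument applies. The second part is bounded by $C\ell^b|\varrho^{-b}F|(\theta t)$. For it we put the derivatives on the kernel, which costs $\ell^{-n}$, and use
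\[
\big(\varrho(t,z)/\ell\big)^{n-b}\lesssim(1+|z-z'|/\ell)^n\qquad\text{for }|z'|\le2\ell .
\]
This proves the assertion about $\mathcal K_\nu$. The same argument with $\theta=0$ proves the assertions about $\mathcal S_\nu$, since $|\tanh z|^{n-b}\p_z^n\p_x^iF_0\in L^2\cap L^\infty$ on $z\ne0$ under the stated hypotheses.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lhelm}]
The Helmholtz decomposition in $L^2(\Omega)$ provides $q$ and $r$, periodic in $x$. It is enough to prove that $\p q\in\X$. In the variables $(x,z)$,
\[
\p_i(\mathsf A_{ij}\p_jq-F_i)=0,\qquad F\in\X,
\]
where $\mathsf A$ is uniformly positive, independent of $t$ and $\e$, and bounded with all its derivatives. Energy estimates bound all $\p_x$ and $t\p_t$ derivatives of $\p q$ in $L^2$.

Put $\mathsf G=(q_x,\ \mathsf A_{2j}\p_jq-F_2)$. Then $\p q$ is a linear combination of $\mathsf G$ and $F$ with smooth bounded coefficients. By the equation, $\p_z\mathsf G$ is the $x$-derivative of such a combination. Hence all $\p_x$ and $t\p_t$ derivatives of $\mathsf G$ and $\p_z\mathsf G$ are bounded in $L^2$, and those of $\mathsf G$ are bounded in $L^\infty$. Differentiating the expression for $\p_z\mathsf G$ and arguing by induction on $n$, we bound $\varrho^n\p_z^n\p_x^i(t\p_t)^j\mathsf G$ in $L^2\cap L^\infty$. Thus $\mathsf G\in\X$, and so $\p q\in\X$.
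\end{proof}

\end{document}
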